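# Serre dimension and the irrationality of smooth Fano hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth complex hypersurface of dimension $N\ge 3$ and degree $d\ge N/2+1$, other than a cubic fourfold, is irrational, and in fact not ruled. The same holds for a large class of complete intersections. For hypersurfaces this proves the irrationality predicted by Katzarkov and Kontsevich from the Serre dimension of the residual category, and extends it to the boundary case, which includes all smooth quartic sixfolds.

## 1. Introduction

Let $X\subset\mathbb P^{N+k}$ be a smooth complex Fano complete intersection of dimension $N\ge3$ and multidegree $(d_1,\dots,d_k)$, with all $d_i\ge2$. Its index is $\iota=N+k+1-\sum d_i$. Kuznetsov and Perry [KP] proved that its residual category has upper Serre dimension
$$\overline{\operatorname{Sdim}}(\mathcal R_X)=N-2\iota/d_{\max}.$$

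This formula originates in the approach of Katzarkov and Kontsevich to rationality. A rational $N$-fold is obtained from $\mathbb P^N$ by blowups and blowdowns with centres of dimension at most $N-2$. One therefore expects $X$ to be irrational when $\overline{\operatorname{Sdim}}(\mathcal R_X)>N-2$, that is, when $\iota<d_{\max}$. This is only a heuristic: Serre dimension can increase on passing to an admissible subcategory [KP, §1.4].

**Theorem A.** *Let $X\subset\mathbb P^{N+1}$ be a smooth hypersurface of dimension $N\ge3$ and degree $d\ge N/2+1$, other than a cubic fourfold. Then $X$ is not ruled. In particular, $X$ is not rational.*

Here *ruled* means birational to a product $Z\times\mathbb P^1$. For $d\ge N+2$ the canonical class is effective and the statement is trivial. The remaining cases are contained in the next theorem.

**Theorem B.** *Let $X$ be a smooth Fano complete intersection of dimension $N\ge3$ with $\iota\le d_{\max}$. Assume that*

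1. *either $\iota=1$, or at most two of the $d_i$ are divisible by $\iota$;*
2. *$X$ is neither a cubic fourfold nor a threefold of multidegree $(2,2)$.*

*Then every smooth projective variety $X'$ birational to $X$ satisfies*
$$h^{N-1,1}(X')\ge h^{N-1,1}(X)>0,$$
*and $X$ is not ruled.*

Condition 1 is automatic in codimension at most two. Both families excluded in condition 2 contain rational varieties.

**Corollary C.** *Let $X$ be a Fano hypersurface as in Theorem A, and let $X'$ be a smooth hypersurface birational to $X$. Then $\deg X'=\deg X$, and $H^N(X,\mathbb Q)\cong H^N(X',\mathbb Q)$ as Hodge structures.*

### Previous results

Irrationality of *every* smooth member is classical for cubic threefolds [CG] and quartic threefolds [IM]. De Fernex [dF] proved it for hypersurfaces of index one in all dimensions. Pukhlikov [Pu] treated general hypersurfaces of index two in large dimension.

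For *very general* hypersurfaces, Kollár [Ko] proved non-ruledness when $d\ge2\lceil (N+3)/3\rceil$. Schreieder [Sc] proved stable irrationality when $d\ge\log_2N+2$, and Nicolaise and Ottem [NO] proved it for quartic fivefolds. These results do not cover quartic sixfolds.

Katzarkov, Kontsevich, Pantev and Yu [KKPY] used Iritani's blowup formula [I1] to define Hodge atoms, and proved that a very general cubic fourfold is irrational. Three recent papers continue this work.

- Cai, Harder and Lee [CHL] prove that all smooth Fano weighted complete intersection fourfolds with $\iota<d_{\max}$ are irrational.
- Brockhof, Galindo, Katzarkov and Muniz Martins [BGKM, Theorem 5.8] prove that every smooth quartic fivefold is irrational.
- Carazolli, Cavenaghi, Katzarkov, Kontsevich and Muniz Martins [CCKKM] extract birational invariants from the exponents of cyclic factors of the quantum connection. They study the rationality of complete intersections and ask when irrationality holds for every smooth member.

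When $\iota<d_{\max}$ and $X$ has no primitive Hodge classes, our results may overlap with [CCKKM]. We claim no priority for the use of exponents.

To our knowledge, what is new here is the theorem for all smooth members in all dimensions, with no assumption on Hodge classes and with the boundary case $\iota=d_{\max}$ included. We do not settle complete intersections that violate condition 1, and we make no claim about stable rationality.

### Method

The quantum connection splits formally into *blocks*. If $X$ is rational, the block containing its primitive cohomology must occur in a variety $Y$ of dimension at most $N-2$. Since $h^{N-1,1}(X)\ne0$, such a $Y$ has dimension $N-2$ and carries a holomorphic top form. For $N=4$ this is the starting point of [KKPY], where the classification of surfaces then applies.

Two further ingredients are needed in general.

- In §3 we constrain the block containing the top forms of $Y$, in any dimension. We use a minimal model of $Y$ and a perturbation of the complex structure away from a divisor.
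- In §4 we determine the block of $X$ at the generic point of big quantum cohomology. The main difficulty is to show that deforming along primitive Hodge classes does not split it.

The two descriptions are incompatible (§5).

## 2. Blocks

Varieties are smooth, projective and connected over $\mathbb C$ unless stated otherwise. This section is a version of the formalism of [KKPY] that retains the connection in the variable $z$.

Let $G$ be the universal Hodge group. It is a pro-reductive $\mathbb Q$-group acting on each polarizable rational Hodge structure through its Hodge group. The invariants $H^*(V)^G\subset H^*(V,\mathbb C)$ are spanned by the Hodge classes. Equivariant maps preserve the *Hochschild degree* $p-q$.

Consider the genus zero quantum product $\star$ of $V$ with parameter
$$\tau=\sum_p\tau_p\in H^*(V)^G,\qquad \tau_p\in H^{2p}(V).$$
Give the coordinates of $\tau_p$ degree $1-p$, and give the Novikov monomial $Q^\beta$ degree $c_1(V)\cdot\beta$. Curve classes are taken modulo numerical equivalence.

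Let $R_V$ be the ring of finite sums of homogeneous series
$$\sum_{\beta\ \mathrm{effective}}Q^\beta e^{\tau_1\cdot\beta}f_\beta,$$
where each $f_\beta$ is a polynomial in the coordinates of the $\tau_p$ with $p\ne1$. It is a domain. By the divisor and dimension axioms it contains the structure constants of $\star$.

Let $\Bbbk$ be an algebraically closed field containing $R_V$. Put
$$E=c_1(V)+\sum_p(1-p)\tau_p,\qquad U=E\star,\qquad \mu|_{H^j(V)}=\tfrac12(j-\dim V).$$
On $H^*(V)\otimes\Bbbk[[z]]$ consider the $\Bbbk$-linear, $G$-equivariant operator
$$\mathcal D=z\partial_z+z^{-1}U+\mu .$$
Our $z$ is the negative of the variable in [I1].

By the formal splitting lemma [Wa, §11], there is a unique decomposition
$$H^*(V)\otimes\Bbbk[[z]]=\bigoplus_\lambda M_\lambda$$
that is stable under $z\mathcal D$ and lifts the generalized eigenspace decomposition of $U$. By uniqueness it is $G$-stable and compatible with extension of $\Bbbk$.

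A **block** of $V$ is one of the modules $M_\lambda$, with its $G$-action and the operator $\mathcal D_\lambda=\mathcal D-\lambda/z$. When discussing a single block we write $(M,\mathcal D)$ for $(M_\lambda,\mathcal D_\lambda)$. Two blocks are *equivalent* if they become isomorphic after their fields are embedded, over $\mathbb C$, into a common field. Let $\mathcal B(V)$ be the set of equivalence classes of blocks of $V$.

On $M_{\lambda'}[z^{-1}]$ with $\lambda'\neq\lambda$, the operator $\mathcal D_\lambda$ lowers the $z$-adic order of every nonzero element by exactly one. Hence:

$(*)$ *Every finite-dimensional $\mathcal D_\lambda$-stable $\Bbbk$-subspace of $H^*(V)\otimes\Bbbk[[z]]$ lies in $M_\lambda$.*

We now state the blowup formula. Let $\varphi\colon\widetilde V\to V$ be the blowup along $i\colon Z\hookrightarrow V$, of codimension $c\ge2$, with exceptional divisor $D$. Put $V_0=V$ and $V_1=\dots=V_{c-1}=Z$. Let
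$$\mathcal O_0=\mathbb C((q^{-1/(2c-2)}))[[Q]],\qquad \mathcal O=\mathcal O_0[[\tilde\tau]],$$
where $Q$ is the Novikov variable of $V$ and $\tilde\tau\in H^*(\widetilde V)^G$. Send the Novikov monomials of $\widetilde V$, $V$ and $Z$ respectively to
$$Q^{\varphi_*\beta}q^{-D\cdot\beta},\qquad Q^\beta,\qquad Q^{i_*\beta}q^{-c_1(N_{Z/V})\cdot\beta/(c-1)}.$$

**Theorem 2.1** (Iritani [I1, Theorem 5.18]; for equivariance see [I2]). *There are elements $\varsigma_j\in H^*(V_j)^G\otimes\mathcal O$ with the following properties.*

1. *The components of $u_j=\varsigma_j-\varsigma_j|_{\tilde\tau=0}$ are formal coordinates, so that $\mathcal O=\mathcal O_0[[u_0,\dots,u_{c-1}]]$.*
2. *The substitution $\tau=\varsigma_j$ defines a homomorphism $R_{V_j}\to\mathcal O$.*
3. *There is a $G$-equivariant isomorphism of $\mathcal O[[z]]$-modules*
$$H^*(\widetilde V)\otimes\mathcal O[[z]]\cong\bigoplus_jH^*(V_j)\otimes\mathcal O[[z]]$$
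*that intertwines the operators $\mathcal D$.*

**Corollary 2.2.** *We have $\mathcal B(\widetilde V)=\mathcal B(V)\cup\mathcal B(Z)$. Consequently, if a block of $V$ is not a block of any variety of dimension at most $\dim V-2$, then it is a block of every variety birational to $V$.*

*Proof.* The map $R_{\widetilde V}\to\mathcal O$ is injective, since distinct Novikov monomials have distinct images.

The maps $R_{V_j}\to\mathcal O$ are also injective. Take a nonzero element of $R_{V_j}$. Among the $\beta$ with $f_\beta\neq0$, consider the finitely many of least degree with respect to an ample class on $V$. The part of the image of that $Q$-degree is a sum of terms
$$e^{u_{j,1}\cdot\beta}\cdot(\text{nonzero polynomial in the other components of }u_j).$$
It is nonzero because distinct exponentials are linearly independent.

We may therefore compute all the blocks over an algebraic closure of $\operatorname{Frac}\mathcal O$. Differentiation with respect to the $H^0$-component of $u_j$ extends to this field. It sends each eigenvalue of $U$ on the $j$-th summand to $1$, and each eigenvalue on another summand to $0$. So distinct summands have no common eigenvalue, and the first assertion follows from Theorem 2.1. The second follows from weak factorization [AKMW]. ∎

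## 3. Varieties with a holomorphic top form

Let $Y$ have dimension $m\ge1$ and $h^{m,0}(Y)\ne0$. Call $a\in H^*(Y)$ **classical** if every genus zero Gromov–Witten invariant with $\beta\ne0$ and an insertion $a$ vanishes. In that case $b\star a=b\cup a$ for all $b$.

**Lemma 3.1.** *The point class and all classes in $H^{m,0}(Y)$ are classical.*

*Proof.* For $\beta\neq0$, the image $Z$ of an evaluation map $\overline M_{0,n}(Y,\beta)\to Y$ is closed and covered by rational curves. Since $Y$ is not uniruled, $\dim Z<m$. The point class therefore restricts to zero on $Z$. A class in $H^{m,0}(Y)$ restricts into $F^mH^m(Z)$, which is zero by [D2, 8.2.4]. ∎

It follows that $U$ acts on $H^{m,0}(Y)$ as the scalar $\tau_0$. So $M_{\tau_0}$ is the only block of $Y$ in which Hochschild degree $m$ occurs. We call it the **principal block**. It cannot occur in a variety of smaller dimension, so by Corollary 2.2 it is a birational invariant of $Y$.

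**Lemma 3.2.** *Let $D\subset Y$ be a reduced divisor, possibly empty. Suppose that $K_Y\equiv\epsilon\omega+\Delta$, where $\omega$ is an ample class, $\epsilon\in\{0,1\}$, and $\Delta$ is an effective $\mathbb Q$-divisor supported on $D$. If $\gamma\in H_l(Y\setminus D,\mathbb Q)$ and $l\le3+2\epsilon$, then the Poincaré dual of $\gamma$ in $Y$ is classical.*

*Proof.* By Thom's theorem, a nonzero multiple of $\gamma$ is represented by a smooth map $g\colon\Sigma\to Y\setminus D$ from a closed oriented $l$-manifold. Choose an open set $W\supset g(\Sigma)$ whose closure misses $D$, and a Kähler form in the class $\omega$.

Choose a compatible almost complex structure $J$ that equals the given complex structure outside $W$ and is generic subject to this condition. Then every simple $J$-holomorphic sphere meeting $W$ is regular [MS, §§3.1–3.2, in particular Remark 3.2.3].

Let $u$ be such a sphere. Near $D$ the complex structure is unchanged, so local equations of $D$ pull back to holomorphic functions under $u$. Since $u$ is not contained in $D$, it meets each component of $D$ nonnegatively. Also $\omega\cdot u>0$. Hence the integer $c_1(Y)\cdot u$ is at most $-\epsilon$.

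These spheres, with one marked point and modulo reparametrization, thus form countably many manifolds of real dimension
$$2m+2c_1(Y)\cdot u-4\le 2m-4-2\epsilon .$$
This number plus $l$ is less than $2m$. By Sard's theorem, a small perturbation of $g$ inside $W$ misses all these spheres.

Every point in the image of a nonconstant genus zero stable map lies on a simple sphere. So, for $\beta\ne0$, the evaluation maps of the compact space $\overline M_{0,n}(Y,\beta,J)$ miss $g(\Sigma)$. The class dual to $\gamma$ vanishes on $Y\setminus g(\Sigma)$, so the symplectic Gromov–Witten invariants with this insertion vanish. These agree with the algebraic invariants [LT, Si]. ∎

**Proposition 3.3.** *Let $(M,\mathcal D)$ be the principal block of $Y$. After extending $\Bbbk$, the following statements hold, and they remain true over any further extension.*

*If $m\le2$, every eigenvalue of $\mathcal D$ on $M^G[z^{-1}]$ lies in $\frac m2+\mathbb Z$.*

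*If $m\ge3$, at least one of the following holds.*

**(a)** *There are $s_0,s_1\in M^G$, linearly independent modulo $zM$, with*
$$\mathcal Ds_0=\tfrac m2s_0,\qquad \mathcal Ds_1=(\tfrac m2-1)s_1 .$$

**(b)** *There are $s_0,s_1,s_2\in M^G$, with $s_0\notin zM$, such that $\mathcal D-\frac m2$ maps $s_2\mapsto s_1\mapsto s_0\mapsto0$.*

*Proof.* We may replace $Y$ by any smooth projective birational model. Throughout, $\mathcal D=z\partial_z+z^{-1}(U-\tau_0)+\mu$.

Suppose $m\le2$. We may assume $K_Y$ is nef. The entries of $U-\tau_0$ then involve only variables of nonpositive degree. By homogeneity, $U-\tau_0$ raises cohomological degree by at least $2$. So $\mathcal D$ preserves the lattice
$$\Gamma=\bigoplus_pz^{-p}H^{2p}(Y)^G\otimes\Bbbk[[z]],$$
and $\mathcal D+\frac m2$ is nilpotent on $\Gamma/z\Gamma$. An eigenvector in $z^n\Gamma\setminus z^{n+1}\Gamma$ therefore has eigenvalue $n-\frac m2$.

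Now suppose $m\ge3$.

*Case 1: on some model, $K_Y$ is numerically equivalent to an effective $\mathbb Q$-divisor whose components do not span $N^1(Y)_{\mathbb Q}$.*

Let $D$ be its support. Choose a nonzero class $\gamma\in H_2(Y,\mathbb Q)$, in the span of the curve classes, that is orthogonal to every component of $D$. The exact sequence
$$H_2(Y\setminus D)\to H_2(Y)\to H^{2m-2}(D)$$
shows that $\gamma$ comes from $Y\setminus D$. Its dual class $s_1$ is classical by Lemma 3.2. Since $K_Y\cdot\gamma=0$, we have $Us_1=\tau_0s_1$. Let $s_0$ be the point class. By $(*)$ both classes lie in $M^G$, and (a) holds.

Case 1 applies whenever $Y$ is not of general type. Indeed, let $\Delta\in|K_Y|$. If its components spanned $N^1(Y)_{\mathbb Q}$, a large multiple of $\Delta$ would be numerically the sum of an ample and an effective divisor, and $K_Y$ would be big.

Suppose then that $Y$ is of general type. By [BCHM] it has a projective $\mathbb Q$-factorial terminal minimal model $Y_0$, and $K_{Y_0}$ is semiample by the basepoint-free theorem. Replace $Y$ by a resolution $\pi\colon Y\to Y_0$ that is an isomorphism over the smooth locus. Its exceptional locus is a divisor $D=D_1\cup\dots\cup D_e$. We have
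$$K_Y\equiv L+\sum b_iD_i,\qquad L=\pi^*K_{Y_0},\qquad b_i>0,$$
and $\rho(Y)\ge\rho(Y_0)+e$.

By Bertini's theorem, a multiple of $L$ is represented by a prime divisor. So $K_Y$ is numerically equivalent to an effective $\mathbb Q$-divisor with $e+1$ components. If $\rho(Y_0)\ge2$, we are again in Case 1.

*Case 2: $Y$ is of general type and $\rho(Y_0)=1$.*

Now $K_{Y_0}$ is ample. There is an effective exceptional divisor whose negative is $\pi$-ample [KM, Lemma 2.62]. Hence $L$, and therefore $K_Y$, is the sum of an ample class and an effective $\mathbb Q$-divisor supported on $D$. So Lemma 3.2 applies with $\epsilon=1$.

Terminal varieties are smooth in codimension two [KM, Corollary 5.18]. A general complete intersection surface of very ample pluricanonical divisors therefore lies in the smooth locus of $Y_0$. It follows that $L^{m-2}$, $L^{m-1}$ and $L^m$ are dual to cycles in $Y\setminus D$. They are classical, and their products with each $D_i$ vanish. Thus, for some $c\in\Bbbk$,
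$$(U-\tau_0)L^m=0,\qquad (U-\tau_0)L^{m-1}=-L^m,\qquad (U-\tau_0)L^{m-2}=-L^{m-1}-cL^m .$$
The elements
$$s_0=L^m,\qquad s_1=-zL^{m-1},\qquad s_2=z^2L^{m-2}+czL^m$$
satisfy the relations in (b). They lie in $M^G$ by $(*)$. ∎

## 4. The block of a complete intersection

In this section $X$ is a smooth Fano complete intersection with $N\ge3$ and $\iota\le d_{\max}$, other than a cubic fourfold. Write $H^*(X)=A\oplus P$, where $A$ is spanned by the powers of the hyperplane class $H$ and $P$ is the primitive cohomology.

For a Fano complete intersection of dimension $N\ge3$, the inequality $\iota\le d_{\max}$ is equivalent to $h^{N-1,1}\ne0$; see [D1] or [KP, §1.3].

Let $a_1,\dots,a_r$ be the numbers $c/d_i$ with $1\le i\le k$ and $1\le c<d_i$, listed with multiplicity. Thus
$$r=\sum(d_i-1)=N+1-\iota .$$
If $N$ is even, then $r\ge3$. Otherwise we would have $3\le N-1\le\iota\le d_{\max}\le r+1\le3$, and $X$ would be a cubic fourfold.

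**Theorem 4.1.** *Over a suitable field $\Bbbk$, the variety $X$ has a block $(M,\mathcal D)$ with $M/zM\cong(P\oplus\mathbb C^r)\otimes\Bbbk$ as a $G$-module, where $G$ acts trivially on $\mathbb C^r$. There are $\mathcal D$-stable $\Bbbk$-subspaces $S',S''\subset M^G$ with the following properties.*

1. *The natural map $(S'\oplus S'')\otimes_\Bbbk\Bbbk((z))\to M^G[z^{-1}]$ is an isomorphism.*
2. *We have $\dim S'=r$, and the eigenvalues of $\mathcal D$ on $S'$, with multiplicity, are the numbers $\frac N2-\iota a_j$. On $S''$ the operator $\mathcal D$ is the identity.*
3. *The image of $S'\oplus S''$ in $M/zM$ is one-dimensional.*
4. *If $s\in S'$ and $\mathcal D^ns\in zM$ for all $n\ge0$, then $s=0$.*

These properties are preserved by extension of $\Bbbk$. The largest eigenvalue on $S'$ is $\frac N2-\iota/d_{\max}$, which is half the upper Serre dimension of $\mathcal R_X$.

The proof has five steps.

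### Step 1. Reduction by monodromy

Since $X$ is Fano of Picard rank one, setting $Q=1$ embeds $R_X$ in $\mathbb C[[\tau]]$. Write $\tau=t+\mathbf x$ with $t\in A$ and $\mathbf x\in P^G$. Use the basis $1,H,\dots,H^N$ of $A$, and let $y$ be the coordinate of $t$ along $H$.

The monodromy group of the family of complete intersections is Zariski dense in $\mathrm{Sp}(P)$ for $N$ odd, and in $\mathrm O(P)$ for $N$ even ([D3, §4.4], [Be]; see also [ABPZ, §4]). Even-dimensional intersections of two quadrics are exceptions, but they lie outside our range. By deformation invariance, the Gromov–Witten invariants are invariant under these groups.

In particular, as in [Hu], for $N$ even the genus zero potential on $A\oplus P$ has the form
$$F=\Phi(t,\rho),\qquad \rho=\tfrac12(\mathbf x,\mathbf x).$$

Suppose $P^G\ne0$, so that $N$ is even. The intersection form is nondegenerate on $P^G$. Choose $v\in P^G$ with $(v,v)=1$. Over $\Bbbk$, some element of $\mathrm O(P^G)$ carries the generic vector $\mathbf x$ to $xv$, where $x^2=(\mathbf x,\mathbf x)$.

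This element commutes with $G$ and $\mu$. The third derivatives of $F$ are $\mathrm O(P)$-equivariant polynomials in $\mathbf x$ with coefficients in $\mathbb C[[t,\rho]]$, so it conjugates $U(t,\mathbf x)$ into $U(t,xv)$. We may therefore compute the blocks with $\tau=t+xv$. Put
$$B=A\oplus\mathbb Cv,\qquad R=\mathbb C[[t,x]]\subset\Bbbk .$$
If $P^G=0$, put $B=A$ and $R=\mathbb C[[t]]$, and omit everything below that involves $v$ or $x$.

Let $P'=B^\perp$. It contains $H^{N-1,1}\oplus H^{1,N-1}$, so $\dim P'\ge2$. The isometry group of $P'$ fixes $B$ pointwise and acts irreducibly and nontrivially on $P'$. Hence $B\otimes R$ is a subalgebra for $\star$, and there is an algebra homomorphism $\chi\colon B\otimes R\to R$ with
$$a\star w=\chi(a)w\qquad(a\in B,\ w\in P').$$

Define $\sigma\in B\otimes R$ by $(\sigma,a)=\chi(a)$. Invariance under $-1$ on $P'$ and the Frobenius property give $w\star w'=(w,w')\sigma$ for $w,w'\in P'$. We then have
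$$a\star\sigma=\chi(a)\sigma,\qquad(\sigma,1)=1,\qquad\chi(\sigma)=0.\tag{4.1}$$
The first two identities hold because $\chi$ is a homomorphism. For the third, associativity gives $(w,w')\chi(\sigma)w''=(w',w'')\chi(\sigma)w$. Choose $w,w''$ independent and $(w,w')\ne0$.

Put $\lambda=\chi(E)$. Flatness of the quantum connection gives $\partial_aU=a\star+[a\star,\mu]$. Restricting to $P'$, where $\mu=0$, we find $\partial_a\lambda=\chi(a)$.

### Step 2. Flat sections and scalar solutions

Since $\chi=d\lambda$, the operators
$$\nabla_a=\partial_a-z^{-1}\bigl(a\star-\chi(a)\bigr)\qquad(a\in B)$$
commute with each other and with $\mathcal D_\lambda$. Every vector in $B\otimes\mathbb C((z))$ is the value at the origin of a unique flat section
$$s\in B\otimes\mathbb C((z))[[t,x]].$$

We call the function $h=(s,1)$ a **solution**. Flatness gives
$$s=h\sigma+z\operatorname{grad}h,\tag{4.2}$$
so $h$ determines $s$. From $\nabla_Es=0$ we get $\mathcal D_\lambda s=(z\partial_z+\partial_E+\mu)s$. Thus $\mathcal D_\lambda$ acts on solutions by
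$$h\longmapsto\bigl(z\partial_z+\partial_E+\tfrac N2\bigr)h.\tag{4.3}$$

*The function $h=x$ is a solution.* Indeed, on $B$ we have $\partial_w\partial_{w'}F=(w,w')\Phi_\rho$ for $w,w'\in P'$, so $\chi=d\Phi_\rho$. Differentiating $\partial_xF=x\Phi_\rho$ twice gives
$$a\star v=\chi(a)v+\partial_a(x\sigma).$$
Together with (4.1), this says that $zv+x\sigma$ is flat. Its pairing with $1$ is $x$. Since $\partial_Ex=(1-\frac N2)x$, formula (4.3) shows that $\mathcal D_\lambda$ fixes this section.

To obtain differential equations for solutions, define operators on $B\otimes R[[z]]$ by
$$\delta_a=z\partial_a+a\star-\chi(a),$$
and write $\delta_y=\delta_H$ and $\delta_x=\delta_v$. For flat $s$ we have
$$z\partial_a(s,b)=(s,\delta_ab).\tag{4.4}$$
The elements
$$1,\ \delta_y1,\ \dots,\ \delta_y^N1,\ \delta_x1\tag{4.5}$$
form a basis of $B\otimes R[[z]]$. To see this, reduce modulo the maximal ideal and use that $H^{\star n}$ equals $H^n$ plus terms of lower cohomological degree.

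The involution $(x,v)\mapsto(-x,-v)$ preserves the quantum product and $\chi$. A flat section is invariant under it exactly when its value at the origin lies in $A\otimes\mathbb C((z))$. These sections correspond to the solutions that are even in $x$.

### Step 3. Solutions on the line $\tau=yH$

Put $C=\prod d_i^{d_i}$. Put $c_0=\prod d_i!$ if $\iota=1$, and $c_0=0$ otherwise. Givental's mirror theorem [Gi, §§9–10] says that on this line the operator $\delta=z\partial_y+H\star+c_0e^y$ satisfies
$$\delta^{N+1}1=Ce^y\prod_{j=1}^r(\delta+a_jz)\,1 .$$
Setting $z=0$, we see that $H\star+c_0e^y$ has characteristic polynomial
$$T^r(T^\iota-Ce^y)\tag{4.6}$$
on $A$.

On the line, $\sigma$ is ambient by parity. By (4.1) it is a nonzero eigenvector of $H\star$ with $\sigma\star\sigma=0$. The eigenspace of a simple root is spanned by an idempotent, so $\chi(H)+c_0e^y$ is a multiple root of (4.6). It is therefore zero, and $\delta=\delta_y$.

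By (4.4), the restriction of a solution to the line satisfies
$$z^\iota\partial_y^{N+1}h=Ce^y\,p(\partial_y)h,\qquad p(T)=\prod_j(T+a_j).\tag{4.7}$$
Restriction is injective on even solutions, because $1,\dots,\delta_y^N1$ span $A$ on the line. Counting dimensions over $\mathbb C((z))$, we conclude that every solution of (4.7) in $\mathbb C((z))[[y]]$ extends to a unique even solution.

Let $W\subset\mathbb C[[y]]$ be the $r$-dimensional kernel of $p(\partial_y)$. Since $0<a_j<1$, the operator $p(\partial_y)$ is invertible on $e^{-ny}W$ for $n\ge1$. For $\phi\in W$, define $\phi_n\in e^{-ny}W$ by
$$\phi_0=\phi,\qquad p(\partial_y)\phi_{n+1}=C^{-1}e^{-y}\partial_y^{N+1}\phi_n .$$
Then $\sum_nz^{\iota n}\phi_n$ solves (4.7). Let $h_\phi$ be its even extension and $s_\phi$ the corresponding flat section.

Induction gives $(\partial_y\phi)_n=(\partial_y+n)\phi_n$. On the line, $\partial_E=\iota\partial_y$. So (4.3) yields
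$$\mathcal D_\lambda s_\phi=s_{\Theta\phi},\qquad\Theta=\tfrac N2+\iota\partial_y .\tag{4.8}$$

### Step 4. The solutions $h_\phi$ have no poles in $z$

Call a series *regular* if it contains no negative powers of $z$. Each $h_\phi$ is regular on the line. We first prove that it is regular on the plane $\tau=yH+xv$. This is needed only for even $N$, so we may use $r\ge3$.

On the plane, expand in the basis (4.5):
$$\delta_y\delta_x1=\sum_{n=0}^N\alpha_n\delta_y^n1+\alpha'\delta_x1,\qquad\delta_x^21=\sum_{n=0}^N\beta_n\delta_y^n1+\beta'\delta_x1.\tag{4.9}$$
The coefficients lie in $\mathbb C[[y,x,z]]$. The $\alpha_n$ and $\beta'$ are odd in $x$, while $\alpha'$ and the $\beta_n$ are even.

By (4.4), these relations give differential equations for all solutions. Applying them to $h=x$ gives $\alpha_0x+z\alpha'=0$ and $\beta_0x+z\beta'=0$. Hence
$$(\alpha_0,\alpha')=(-z\alpha,x\alpha),\qquad(\beta_0,\beta')=(-z\beta,x\beta)$$
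for some power series $\alpha$ and $\beta$.

Let $f_1,g_1,f_2,g_2$ be the values at $z=0$ of $\alpha_1,\alpha,\beta_1,\beta$, and put
$$T_i=f_i\partial_y+g_i(x\partial_x-1).$$
After division by $z^2$, the equations take the form
$$h_{xy}=z^{-1}T_1h+xL_1h,\qquad h_{xx}=z^{-1}T_2h+L_2h.\tag{4.10}$$
Here $f_1,g_1$ are odd in $x$ and $f_2,g_2$ are even. The $L_i$ are polynomials in $\partial_y$ and $x\partial_x$ with coefficients in $\mathbb C[[y,x^2,z]]$.

We claim that
$$f_1g_2=f_2g_1.\tag{4.11}$$
Work in the algebra $B\otimes\operatorname{Frac}\mathbb C[[y,x]]$, and let $\mathfrak m=\ker\chi$. By (4.1), $\sigma$ is a nonzero element of $\mathfrak m$ with $\sigma\star\mathfrak m=0$. So $\mathfrak m$ is not generated by an idempotent, and therefore $\mathfrak m\ne\mathfrak m^2$.

The space $\mathfrak m/\mathfrak m^2$ is spanned by $\bar H=H-\chi(H)$ and $\bar v=v-\chi(v)$. Setting $z=0$ in (4.9) gives the two relations $f_i\bar H+xg_i\bar v=0$ in this space. As the space is nonzero, their determinant vanishes. This proves (4.11).

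We now show that $T_2=0$. Suppose not, and write
$$T_2=x^{2l-2}\bigl(f\partial_y+g(x\partial_x-1)\bigr)+O(x^{2l}),$$
where $l\ge1$ and $f,g\in\mathbb C[[y]]$ are not both zero.

For $\phi\in W$, write $h_\phi=\sum_jh_jx^{2j}$ on the plane. Then $h_0$ is regular and $h_0|_{z=0}=\phi$. The coefficient of $x^{2j-2}$ in the second equation of (4.10) expresses $h_j$ in terms of $h_0,\dots,h_{j-1}$. It shows that $h_j$ is regular for $j<l$, and that
$$2l(2l-1)h_l\equiv z^{-1}(f\phi'-g\phi)\tag{4.12}$$
modulo regular series.

Suppose that, for some $1\le j\le l$, we can write
$$T_1=x^{2j-1}\bigl(\tilde f\partial_y+\tilde g(x\partial_x-1)\bigr)+O(x^{2j+1})$$
with $\tilde f,\tilde g\in\mathbb C[[y]]$. This is possible for $j=1$. The first equation of (4.10) then gives
$$2j\,\partial_yh_j\equiv z^{-1}(\tilde f\phi'-\tilde g\phi)\tag{4.13}$$
modulo regular series.

A nonzero linear differential operator of order at most two cannot annihilate $W$, because $\dim W=r\ge3$. If $j<l$, the left side of (4.13) is regular for every $\phi$, so $\tilde f=\tilde g=0$. We may therefore increase $j$ until $j=l$.

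Comparing (4.12) and (4.13), we obtain
$$(f\phi'-g\phi)'=(2l-1)(\tilde f\phi'-\tilde g\phi)\qquad\text{for all }\phi\in W.$$
Again all coefficients of this differential equation vanish. Hence $f=0$ and $g=-(2l-1)\tilde f$. The coefficient of $x^{4l-3}$ in (4.11) gives $\tilde fg=f\tilde g=0$. So $g=0$ as well, a contradiction.

Thus $T_2=0$. The second equation of (4.10) now shows, by induction on $j$, that $h_\phi$ is regular on the plane.

It remains to treat the other coordinates. For $a\in B$, expand
$$\delta_a1=\sum_n\gamma_n\delta_y^n1+\gamma'\delta_x1 .$$
Setting $z=0$ and applying $\chi$ shows that $z$ divides $\gamma_0$. By (4.4), every solution satisfies
$$\partial_ah=\frac{\gamma_0}{z}h+\sum_{n\ge1}\gamma_nz^{n-1}\partial_y^nh+\gamma'\partial_xh .$$
The right side has regular coefficients and involves only derivatives along the plane (or the line, if $P^G=0$). Induction on the total degree in the remaining coordinates gives $h_\phi\in R[[z]]$. By (4.2), $s_\phi\in B\otimes R[[z]]$.

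### Step 5. Conclusion

Put
$$S'=\operatorname{span}_\Bbbk\{s_\phi:\phi\in W\},\qquad S''=\Bbbk\,(zv+x\sigma)\oplus z\,(P')^G\otimes\Bbbk .$$
On $P'\otimes\Bbbk[[z]]$ we have $\mathcal D_\lambda=z\partial_z$. With Step 2 and (4.8), this shows that $S'$ and $S''$ are $\mathcal D_\lambda$-stable and that $\mathcal D_\lambda$ is the identity on $S''$. By $(*)$, the block $M=M_\lambda$ contains $S'$, $S''$ and $P'$.

Choose a basis $\phi^1,\dots,\phi^r$ of $W$. The solutions $h_{\phi^i}$ are independent over $\mathbb C((z))$, as one sees on the line modulo $z$. They are even and $x$ is odd. So the flat sections $s_{\phi^i}$ and $zv+x\sigma$ have independent values at the origin. Some maximal minor of their coordinate matrix is then a nonzero element of $R[[z]]$, and they are independent over $\Bbbk((z))$. Together with (4.8), this proves property 2.

By (4.6), the multiplicity of $\lambda(0)$ as an eigenvalue of $U(0)$ on $B$ is at most $r+1$, or at most $r$ if $B=A$. The generic multiplicity of $\lambda$ is no larger. Our sections attain this bound. This proves property 1 and the description of $M/zM$.

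By (4.2), every element of $S'\oplus S''$ is a multiple of $\sigma$ modulo $z$, and some of these multiples are nonzero. This is property 3.

Finally, $\mathcal D_\lambda^ns_\phi\equiv h_{\Theta^n\phi}\,\sigma$ modulo $z$. The determinant
$$\det\bigl(h_{\Theta^n\phi^i}|_{z=0}\bigr)_{0\le n<r,\ 1\le i\le r}\in R$$
restricts on the line to a nonzero multiple of the Wronskian of $\phi^1,\dots,\phi^r$. It is therefore nonzero, which proves property 4. ∎

## 5. Proofs of the main results

Let $(M,\mathcal D)$ be the block of Theorem 4.1, and put
$$\Lambda=(S'\oplus S'')\otimes_\Bbbk\Bbbk[[z]]\subset M^G .$$
This submodule is $\mathcal D$-stable.

**Lemma 5.1.** *Let $s\in M^G$ be a generalized eigenvector of $\mathcal D$ with real eigenvalue $\alpha>0$. If $\mathcal D^ns\in M$ for all $n\ge0$, then $s\in\Lambda$.*

*Proof.* Suppose not. By property 1 there is a least $j\ge1$ with $z^js\in\Lambda$. Let $\bar s\ne0$ be the image of $z^js$ in $\Lambda/z\Lambda=S'\oplus S''$. It is a generalized eigenvector with eigenvalue $\alpha+j>1$. By property 2 it lies in $S'$.

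For every $n$ we have
$$\mathcal D^n\bar s\equiv\mathcal D^n(z^js)=z^j(\mathcal D+j)^ns\pmod{z\Lambda}.$$
Hence $\mathcal D^n\bar s\in zM$ for all $n$, contradicting property 4. ∎

**Proposition 5.2.** *Under the hypotheses of Theorem B, $M$ is not a block of any variety of dimension at most $N-2$.*

*Proof.* Suppose that $M$ is a block of $Y$, with $m=\dim Y\le N-2$. Hochschild degree $N-2$ occurs in $P$, and hence in $H^*(Y)$. So $m=N-2$, $h^{m,0}(Y)\ne0$, and $M$ is the principal block of $Y$. Extend $\Bbbk$ so that both Proposition 3.3 and Theorem 4.1 apply.

Suppose $N\le4$. Then every $\frac N2-\iota a_j$ lies in $\frac m2+\mathbb Z$. So every $d_i$ divides $\iota$, and $\iota=d_{\max}$. Since $N=\iota-1+\sum(d_i-1)$, the only possibilities are the $(2,2)$ threefold, the cubic fourfold and the $(2,2,2)$ fourfold. All three are excluded by the hypotheses.

Suppose $N\ge5$, so that $\frac m2>1$. In both cases of Proposition 3.3, Lemma 5.1 shows that all the $s_i$ lie in $\Lambda$.

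In case (a), the image of $\Lambda$ in $M/zM$ has dimension at least two. This contradicts property 3.

In case (b), $s_0$ has nonzero image in $\Lambda/z\Lambda$. So $\frac m2=\frac N2-1$ is an eigenvalue of $\mathcal D$ on $S'\oplus S''$ of multiplicity at least three. Since $\frac m2\ne1$, property 2 shows that $\iota a_j=1$ for at least three indices $j$.

This never happens if $\iota=1$. If $\iota\ge2$, there is exactly one such index for each $d_i$ divisible by $\iota$. Either way condition 1 is contradicted. ∎

**Proof of Theorems A and B.** Let $X'$ be birational to $X$. By Proposition 5.2 and Corollary 2.2, $M$ is a block of $X'$. So $P\otimes\Bbbk$ embeds $G$-equivariantly in $H^*(X')\otimes\Bbbk$.

The part of $H^*(X')$ of Hochschild degree $N-2$ is
$$H^{N-2,0}\oplus H^{N-1,1}\oplus H^{N,2}.$$
The outer terms both have dimension $h^{N-2,0}(X')=h^{N-2,0}(X)=0$. Hence $h^{N-1,1}(X')\ge h^{N-1,1}(X)>0$.

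If $X$ were ruled, we could take $X'=Z\times\mathbb P^1$ with $Z$ smooth and projective of dimension $N-1$. The Künneth formula and duality on $Z$ would give
$$h^{N-1,1}(X')=h^{N-1,1}(Z)+h^{N-2,0}(Z)=2h^{N-2,0}(Z)=2h^{N-2,0}(X')=0,$$
a contradiction. This proves Theorem B.

For a hypersurface $\iota=N+2-d$, so $\iota\le d$ is equivalent to $d\ge N/2+1$. Theorem A follows. ∎

**Proof of Corollary C.** The hypersurface $X'$ is uniruled, hence Fano. By Theorem B, $h^{N-1,1}(X')\ne0$, so its index is at most its degree $d'$. It is not a cubic fourfold, since a cubic fourfold has $h^{3,1}=1$, whereas $h^{3,1}(X)\ge21$ when $N=4$.

So Theorem 4.1 applies to $X'$. The block it provides is the only block of $X'$ with nontrivial $G$-action, and it must therefore be equivalent to $M$. The rank of $M$ is
$$\frac{(d-1)^{N+2}+(-1)^N(d-1)}{d}+d-1,$$
which is strictly increasing in $d$. Hence $d'=d$.

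It follows that $H^N(X,\mathbb Q)$ and $H^N(X',\mathbb Q)$ become isomorphic $G$-modules over $\Bbbk$. By the Noether–Deuring theorem they are isomorphic over $\mathbb Q$. As they have the same weight, they are isomorphic Hodge structures. ∎
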